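\documentclass[a4paper,11pt,reqno]{article}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\cd}{{\rm cd}}
\newcommand{\KM}{K^{\rm M}}

\title{Nonsingular Forms and the Cohomological Dimension of Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quotation}
\noindent\small{\bf Abstract.}
Serre asked whether a $C_r$ field has cohomological dimension at most $r$.
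We show that the answer is negative for every $r\geq 1$ if the $C_r$ condition is imposed only on nonsingular systems of forms.
The reason is that, for primes $p\geq 5$, a smooth complete intersection in the Tsen--Lang range splits no non-zero class of degree $r+1$ in Milnor $K$-theory modulo $p$.
Our fields have cohomological dimension $r+1$ and are $C_{r+1}$.
They also satisfy the $C_r$ condition for all forms, singular or not, whose degree avoids a set of density zero.
Serre's question for arbitrary forms is not decided here.
\end{quotation}

\section*{Introduction}

\subsection*{Background.}
A field is called $C_r$ if every form of degree $d$ in $N>d^r$ variables over it has a non-trivial zero.
In \cite{Serre} II.4.5, Serre raised the following question and expected a positive answer:
\begin{center}
(\dag)~\parbox[t]{13cm}{\textit{Does the $C_r$ condition force the cohomological dimension to be at most $r$?}}
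\end{center}
For $r=1$ this is classical, and for $r=2$ it follows from the work of Merkurjev and Suslin.
At the prime $2$ it is a consequence of the Milnor conjecture.
Krashen and Matzri \cite{KrashenMatzri} showed that a $C_r$ field has $\cd_3\leq r$ if $r\leq 4$, and $\cd_p\leq\lceil (r-2)\log_2p+1\rceil$ if $r\geq 3$.
In general (\dag) is open.
The converse implication is false, by examples of Ax \cite{Ax}, Merkurjev \cite{Merkurjev} and Colliot-Th\'el\`ene and Madore \cite{CTM}.

The positive results all rest on one device.
To a symbol of length $m$ modulo $p$ one attaches a form of degree $p$ in many variables whose isotropy kills the symbol.
For $p=2$ this is the Pfister form, which is nonsingular.
For odd $p$, the forms giving the sharp bound are built from norms of central simple algebras or Albert algebras, and they are singular.

\subsection*{Aim and results.}
We determine whether nonsingular forms can play the same role at the other primes.
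Call a system of forms $f_1,\dots,f_l$ \textbf{nonsingular} if its Jacobian matrix has rank $l$ at each non-trivial common zero over an algebraic closure.
The nonsingular version of (\dag) has a negative answer for every $r$ (see Thm.\ \ref{thm:field} and Cor.\ \ref{cor:singular}):

\bigskip\noindent{\bf Theorem A.} {\it
For every $r\geq1$ there is a field $F\supset\CC$ of cohomological dimension $r+1$ over which every nonsingular system of forms of degrees $d_1,\dots,d_l$ in more than $d_1^r+\dots+d_l^r$ variables has a non-trivial zero.
Moreover, $F$ is $C_{r+1}$, and for all $d$ outside a set of density zero, every form of degree $d$ in more than $d^r$ variables over $F$ has a non-trivial zero.}

\bigskip
This falls short of an answer to (\dag) as Serre posed it: for $r\geq3$ we do not know whether $F$ can be chosen to be $C_r$.
It does show that a proof of (\dag) must apply the $C_r$ condition to singular forms over the field in question.

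The main step is the following injectivity statement (see Thm.\ \ref{thm:smooth}).
We write $d_{(p)}$ for the largest power of $p$ dividing $d$.

\bigskip\noindent{\bf Theorem B.} {\it
Let $p\geq5$ be a prime and $k$ a field of characteristic $0$.
Let $Y\subset\PP^{N-1}_k$ be a smooth complete intersection of positive dimension and multidegree $(d_1,\dots,d_l)$, with $N>\sum_i (d_i)_{(p)}^r$.
Then $\KM_m(k)/p\rightarrow\KM_m(k(Y))/p$ is injective for all $m\leq r+1$.}

\bigskip
In particular, no nonsingular form of degree $p$ in $p^r+1$ variables splits a non-zero symbol of length $r+1$.
For $p=2$, a Pfister neighbour of that dimension does.
Theorem B also fails for $p=3$, and it fails for singular $Y$ (see Rem.\ \ref{rem:sharp}).
For $r=1$ it follows from the Lefschetz theorem for the Picard group.
The closest earlier statement for large $r$ is the theorem of Orlov, Vishik and Voevodsky \cite{OVV} that $\KM_m/2$ injects into the function field of a quadratic form of dimension greater than $2^m$.

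For singular systems we lose one in the exponent, and the generic point has to be replaced by a suitable other point (see Thm.\ \ref{thm:general}):

\bigskip\noindent{\bf Theorem C.} {\it
Let $p$ be an odd prime and $k$ a field of characteristic $0$.
Let $Y\subset\PP^{N-1}_k$ be defined by arbitrary forms of degrees $d_1,\dots,d_l$, with $N>\sum_i (d_i)_{(p)}^{r+1}$.
Then each non-zero class in $\KM_{r+1}(k)/p$ stays non-zero over the residue field of some point of $Y$.}

\bigskip
The proof of Theorem B imitates the case of Brauer classes.
If $Y$ splits a central simple algebra, then the hyperplane class of its Brauer--Severi variety induces a geometric divisor class on $Y$, and the Brauer class is the obstruction to defining it over $k$.
By the Lefschetz theorem, a complete intersection of dimension at least $3$ has no obstructed divisor classes.
For a symbol of length $r+1$ we replace the Brauer--Severi variety by a norm variety, and the Picard group by the $r$-th Morava $K$-theory.
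The Lefschetz theorem then controls the relevant class only modulo an ideal whose cube is zero.
For $p\geq5$ this is enough.

That the $r$-th Morava $K$-theory detects symbols of length $r+1$ is known from the work of Sechin and Semenov \cite{SechinSemenov}; see also Lavrenov and Sechin \cite{LavrenovSechin}.
The proof of Theorem C combines Vishik's notion of anisotropy with respect to a Morava $K$-theory \cite{Vishik} with a d\'evissage of the kind used for coherent Euler characteristics in \cite{ELW}.
The passage from Theorems B and C to Theorem A is a tower construction as in \cite{Merkurjev} and \cite{CTM}.

\subsection*{Notation.}
All fields have characteristic $0$, and all forms have positive degree.
Throughout, $p$ is an odd prime, $r\geq1$ is an integer, and
\[
D=p^r-1,\qquad b=\frac{D}{p-1}.
\]
We write $\Omega^*$ and $\Omega_*$ for the algebraic cobordism of \cite{LevineMorel}, and $\LL=\Omega^*(k)$ for the Lazard ring.
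For an integral projective variety $Z$ we fix a projective resolution $\tilde Z\rightarrow Z$, with $\tilde Z=Z$ if $Z$ is smooth.
Points of a scheme need not be closed.

\section{Rational classes in Morava $K$-theory}

We collect the facts on cobordism and on Morava $K$-theory that we need.

\begin{rem}\label{rem:cobordism}
The following results are due to Levine and Morel (\cite{LevineMorel} Thm.\ 3.2.7, 4.4.7 and 4.5.1).
Let $V$ be a projective $k$-scheme.
\begin{enumerate}
\item For $Z\subset V$ closed, the sequence $\Omega_*(Z)\rightarrow\Omega_*(V)\rightarrow\Omega_*(V\smallsetminus Z)\rightarrow0$ is exact.
\item (Generalized degree formula.)
The $\LL$-module $\Omega_*(V)$ is generated by the classes $[\tilde Z\rightarrow V]$ of the integral closed subvarieties $Z\subset V$.
Suppose $V$ is integral and $W\rightarrow V$ is generically finite of degree $e$, with $W$ smooth, projective and integral.
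Then $[W\rightarrow V]-e[\tilde V\rightarrow V]$ is an $\LL$-linear combination of such classes with $Z\neq V$.
\item For $V$ smooth, the natural map $\Omega^*(V)\rightarrow\CH^*(V)$ is surjective with kernel $\LL^{<0}\cdot\Omega^*(V)$.
It commutes with products, pullbacks and pushforwards.
\end{enumerate}
\end{rem}

\begin{rem}\label{rem:morava}
Let $K(r)$ be the topological Morava $K$-theory at $p$ (see e.g.\ \cite{Wurgler}).
It is complex oriented, with coefficient ring $\FF_p[v^{\pm1}]$ and $v$ in degree $-2D$.
As $p$ is odd, it is graded commutative.
We set $v=1$.
For a smooth projective complex variety $V$ this gives a $\ZZ/2D$-graded $\FF_p$-algebra
\[
E(V)=K(r)^*(V(\CC))/(v-1).
\]
It has the following standard properties.
\begin{enumerate}
\item There are pushforward maps satisfying the projection formula, and $E(V\times V')=E(V)\otimes E(V')$.
We write $\int_V:E(V)\rightarrow\FF_p$ for the pushforward to the point.
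It vanishes outside degree $2\dim V$ modulo $2D$.
\item The formal group law satisfies $[p](x)=x^{p^r}$.
Hence the lowest term of $[d](x)$ has degree $d_{(p)}^r$.
\item Let $\Fil^iE(V)$ be the kernel of the restriction to the $(i-1)$-skeleton of $V(\CC)$.
Then $\Fil^i\cdot\Fil^j\subset\Fil^{i+j}$, and $\Fil^i=0$ for $i>2\dim V$.
By the Atiyah--Hirzebruch spectral sequence, $\Fil^i/\Fil^{i+1}$ is a subquotient of $H^i(V(\CC),\FF_p)$.
\end{enumerate}
\end{rem}

Let $k$ be a subfield of $\CC$ and $V$ a smooth projective $k$-variety.
We abbreviate $E(V_\CC)$ to $E(V)$.
Sending $[f:W\rightarrow V]$ to $f_*(1)$ defines the \textbf{realization} $\Omega^c(V)\rightarrow E^{2c}(V)$.
It factors through $\Omega^c(V_\CC)$ and commutes with products, pullbacks, pushforwards and Chern classes (\cite{LevineMorel} Sect.\ 1.2).
We call an element of $E(V)$ \textbf{rational} if it is the realization of an element of $\Omega^*(V)$.
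The rational classes form a graded subring.
They are preserved by pullback and pushforward along $k$-morphisms.

\begin{lem}\label{lem:realization}
Let $V$ be a smooth projective variety over $k\subset\CC$.
\begin{enumerate}
\item The rational classes of degree $0$ are spanned by the realizations of the $[\tilde Z\rightarrow V]$ for which ${\rm codim}(Z)$ is divisible by $D$.
\item The realization of $\omega\in\Omega^c(V_\CC)$ lies in $\Fil^{2c}$.
If $\omega$ maps to zero in $\CH^c(V_\CC)$, it lies in $\Fil^{2c+2D}$.
\end{enumerate}
\end{lem}

\begin{proof}
The realization $\LL\rightarrow\FF_p$ vanishes on $\LL^{-j}$ unless $D$ divides $j$.
So (i) follows from Rem.\ \ref{rem:cobordism} (ii).

For (ii), write $\omega=\sum a_Z[\tilde Z\rightarrow V_\CC]$ with $a_Z\in\LL$ of degree $c-{\rm codim}(Z)\leq0$.
The realization of $[\tilde Z\rightarrow V_\CC]$ vanishes on the complement of $Z$.
By general position, a skeleton of dimension less than $2\,{\rm codim}(Z)$ can be moved into this complement.
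Thus the realization lies in $\Fil^{2\,{\rm codim}(Z)}$, which gives the first claim.
If $\omega$ maps to zero in the Chow group, then by Rem.\ \ref{rem:cobordism} (iii) we may take all $a_Z$ of negative degree.
Only the terms with ${\rm codim}(Z)\geq c+D$ then survive in $E(V)$.
\end{proof}

The next lemma contains everything we use about complete intersections.

\begin{lem}\label{lem:ci}
Let $Y\subset\PP^{N-1}_k$ be a smooth complete intersection of dimension $n\geq1$ and multidegree $(d_1,\dots,d_l)$, with $k\subset\CC$.
Let $S$ be the even part of $E(Y)$.
Let $\Lambda\subset S$ be the subring generated by $h=c_1(\mathcal O(1))$, and put $J=S\cap\Fil^nE(Y)$.
\begin{enumerate}
\item The elements of $\Lambda$ are rational, $S=\Lambda+J$, and $J^3=0$.
\item If $N>\sum_i(d_i)_{(p)}^r$, there is a $z\in\Lambda$ with $\int_Yz\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $h$ is rational.
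By the Lefschetz hyperplane theorem, $H^i(Y(\CC),\FF_p)$ vanishes for odd $i<n$.
For even $i<n$ it is spanned by a power of the hyperplane class, which is the leading term of $h^{i/2}$ in the Atiyah--Hirzebruch spectral sequence.
Hence $\Fil^i\subset\Lambda+\Fil^{i+1}$ for $i<n$, and so $S=\Lambda+J$.
Further, $J^3\subset\Fil^{3n}=0$ because $3n>2n$.

For (ii), let $\iota$ be the embedding of $Y$ and put $w=\sum_i(d_i)_{(p)}^r\leq N-1$.
In $E(\PP^{N-1})=\FF_p[h]/(h^N)$ we have
\[
\iota_*(1)=\prod_i[d_i](h)=uh^w+\text{higher terms},\qquad u\in\FF_p^\times.
\]
Take $z=h^{N-1-w}$.
Then $\iota_*(z)=uh^{N-1}$, and $h^{N-1}$ is the class of a point.
So $\int_Yz=u$.
\end{proof}

\section{Morava $K$-theory of norm varieties}

\subsection*{Norm varieties.}
We use the following results from the proof of the Bloch--Kato conjecture and its sequels.

\begin{thm}\label{thm:norm}
Let $k$ contain the $p$-th roots of unity, and let $\alpha\in\KM_{r+1}(k)/p$ be a non-zero symbol.
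There is a smooth projective geometrically integral $k$-variety $X$ of dimension $D$, called a norm variety of $\alpha$, with the following properties.
\begin{enumerate}
\item For each field extension $L/k$, we have $\alpha_L=0$ if and only if $X_L$ has a closed point of degree prime to $p$.
\item There are classes $\sigma\in\CH^b(X\times X)$ and $H\in\CH^b(X_{k(X)})$ such that $\sigma_{k(X)}=1\times H-H\times1$ and $\deg(H^{p-1})$ is prime to $p$.
\item The kernel of $\KM_*(k)/p\rightarrow\KM_*(k(X))/p$ is the ideal generated by $\alpha$.
\end{enumerate}
\end{thm}

The construction of $X$ and statement (i) are due to Rost and Voevodsky; see \cite{SuslinJoukhovitski}.
The class $\sigma$ is Rost's special correspondence \cite{Rost}; see \cite{KarpenkoMerkurjev} App.\ SC for the form quoted here.
For (iii), see \cite{MerkurjevSuslin} Thm.\ 2.1 and \cite{WeibelZakharevich} Thm.\ 0.1.

As in \cite{OVV}, statement (iii) reduces questions on arbitrary classes to symbols:

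\begin{lem}\label{lem:symbol}
Let $k$ be any field and $0\neq\alpha\in\KM_{r+1}(k)/p$.
There is an extension $L/k$ containing the $p$-th roots of unity such that $\alpha_L$ is a non-zero symbol.
\end{lem}

\begin{proof}
The degree of $k(\mu_p)/k$ is prime to $p$, so $\alpha$ is non-zero over $k(\mu_p)$.
Among all extensions $L$ of $k(\mu_p)$ with $\alpha_L\neq0$, choose one over which $\alpha$ is a sum of the least possible number of symbols.
Let $\beta$ be one of these symbols and $X$ its norm variety.
Over $L(X)$ the class $\alpha$ is a sum of fewer symbols, so it is zero.
By Thm.\ \ref{thm:norm} (iii), $\alpha_L$ is an integer multiple of $\beta$, hence a symbol.
\end{proof}

\subsection*{The rational classes of a norm variety.}
For the rest of this section, let $k$, $\alpha$ and $X$ be as in Thm.\ \ref{thm:norm}, with $k$ finitely generated.
Fix an embedding of $k(X)$ into $\CC$, so that $H$ becomes a class on $X_\CC$.
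Lift $\sigma$ to $\Omega^b(X\times X)$ and $H$ to $\Omega^b(X_\CC)$.
We denote the realizations of these lifts by
\[
\rho\in E^{2b}(X\times X),\qquad t\in E^{2b}(X).
\]
The class $\rho$ is rational.
By Lem.\ \ref{lem:realization} (ii), $t$ and $\rho$ have filtration at least $2b$, and $\rho-(1\otimes t-t\otimes1)$ has filtration at least $2b+2D$.
Therefore
\begin{equation}\label{eq:powers}
\rho^j\equiv(1\otimes t-t\otimes1)^j\mod\Fil^{2jb+2D}\qquad\text{for all }j\geq1.
\end{equation}
Since $pb>D$, we have $t^p=0$.
On the other hand
\[
\kappa:=\int_Xt^{p-1}=\deg(H^{p-1})\bmod p
\]
is non-zero.
Hence the subring $T\subset E(X)$ generated by $t$ is $\FF_p[t]/(t^p)$.
For $0<j<p-1$ the degrees $2jb$ are non-zero and distinct modulo $2D$.
In particular, $\int_Xt^j=0$ for these $j$.

The following lemma is a form of the known fact that the $r$-th Morava motive of a norm variety does not split (cf.\ \cite{SechinSemenov}).
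We give a direct proof.

\begin{lem}\label{lem:constants}
The only rational elements of $T$ are the constants.
\end{lem}

\begin{proof}
The rational classes form a graded subring.
So it suffices to show that $t^j$ is not rational for $1\leq j\leq p-1$.

By Lem.\ \ref{lem:realization} (i), the rational classes of degree $0$ are spanned by $1$ and the classes of closed points.
Each closed point has degree divisible by $p$, by Thm.\ \ref{thm:norm} (i).
As $X(\CC)$ is connected, its class in $E(X)$ is zero.
Thus $t^{p-1}$, which has degree $0$ and is not constant, is not rational.

Now suppose that $t^j$ is rational for some $1\leq j\leq p-2$.
By (\ref{eq:powers}), the classes $(t^j\otimes1)\rho^{p-j}$ and $(t^j\otimes1)(1\otimes t-t\otimes1)^{p-j}$ agree modulo $\Fil^{2pb+2D}E(X\times X)$.
This group is zero, as $2pb+2D>4D$.
Hence
\[
\pr_{2*}\big((t^j\otimes1)\rho^{p-j}\big)
=\sum_{i=0}^{p-j}(-1)^i\binom{p-j}{i}\Big(\int_Xt^{j+i}\Big)t^{p-j-i}
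=\pm(p-j)\,\kappa\,t.
\]
The left side is rational.
So $t$ is rational, and then so is $t^{p-1}$, a contradiction.
\end{proof}

Although $t$ is not rational, a variety which splits $\alpha$ produces a rational polynomial in $t$ with invertible linear coefficient:

\begin{prop}\label{prop:eta}
Let $Y$ be a smooth projective geometrically integral $k$-variety with $\alpha_{k(Y)}=0$.
Then there is a rational class
\[
\eta=\sum_{i=0}^{p-1}y_i\otimes t^i\in E(Y\times X)
\]
such that all $y_i$ have even degree and $y_1\notin\Fil^1E(Y)$.
\end{prop}

\begin{proof}
By Thm.\ \ref{thm:norm} (i), $X_{k(Y)}$ has a closed point of degree $e$ prime to $p$.
Let $W$ be a resolution of its closure in $Y\times X$, with projections $f:W\rightarrow Y$ and $g:W\rightarrow X$.
The map $f$ is generically finite of degree $e$.
Put
\[
\theta=(f\times{\rm id})_*(g\times{\rm id})^*\rho\in E^{2b}(Y\times X).
\]
This class is rational.

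To move it into $E(Y)\otimes T$, we compose with the correspondence $\rho^{p-1}$.
The group $\Fil^{4D}E(X\times X)$ has dimension at most $1$ and contains $t^{p-1}\otimes t^{p-1}\neq0$.
Also $(-1)^i\binom{p-1}{i}\equiv1$ modulo $p$.
So (\ref{eq:powers}) gives
\[
\rho^{p-1}=\sum_{i=0}^{p-1}t^{p-1-i}\otimes t^i+\kappa'\,t^{p-1}\otimes t^{p-1}
\]
for some $\kappa'\in\FF_p$.
Using the projections of $Y\times X\times X$, define the rational class
\[
\eta=\pr_{13*}\big(\pr_{12}^*\theta\cdot\pr_{23}^*\rho^{p-1}\big).
\]
It has the shape $\sum y_i\otimes t^i$ with $y_i$ of even degree.
As $p-1\neq1$, we have $y_1=\pr_{Y*}\big(\theta\cdot(1\otimes t^{p-2})\big)$.

This formula exhibits $y_1$ as the realization of an element of $\Omega^0(Y_\CC)$.
The image of that element in $\CH^0(Y_\CC)$ is
\[
f_*g^*\pr_{1*}\big((1\times H-H\times1)\cdot(1\times H^{p-2})\big)=e\deg(H^{p-1})\,[Y_\CC].
\]
By Lem.\ \ref{lem:realization} (ii), $y_1$ is congruent to the non-zero constant $e\kappa$ modulo $\Fil^{2D}$.
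\end{proof}

\section{Splitting of cohomology classes: nonsingular case}

\begin{thm}\label{thm:smooth}
Let $p\geq5$.
Let $Y\subset\PP^{N-1}_k$ be a smooth complete intersection of positive dimension and multidegree $(d_1,\dots,d_l)$.
If $N>\sum_i(d_i)_{(p)}^r$, then
\[
\KM_m(k)/p\longrightarrow\KM_m(k(Y))/p
\]
is injective for all $m\leq r+1$.
\end{thm}

We begin with some reductions.

\begin{rem}\label{rem:reductions}
The variety $Y$ is geometrically integral, which settles the cases $m\leq1$.
The inequality for $r$ implies the one for all smaller values, so it suffices to treat $m=r+1$.

Suppose that a non-zero $\alpha\in\KM_{r+1}(k)/p$ dies over $k(Y)$.
The hypotheses on $Y$ are stable under field extension.
So by Lem.\ \ref{lem:symbol} we may assume that $k$ contains the $p$-th roots of unity and that $\alpha$ is a symbol.
The variety $Y$, the symbol $\alpha$ and the relation $\alpha_{k(Y)}=0$ are defined over a finitely generated subfield containing these roots of unity, and $\alpha$ is non-zero there.
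Hence we may also assume that $k$ is finitely generated.
\end{rem}

\begin{proof}[Proof of Thm.\ \ref{thm:smooth}]
Suppose the statement is false.
By Rem.\ \ref{rem:reductions} we are in the situation of Prop.\ \ref{prop:eta}.
Let $S$, $\Lambda$, $J$ and $z$ be as in Lem.\ \ref{lem:ci}.
We work in the commutative subring
\[
A=S\otimes T=S[t]/(t^p)\subset E(Y\times X).
\]
For $\xi=\sum_jx_jt^j\in A$ put $\lambda_j(\xi)=\int_Yzx_j$, so that $\pr_{X*}(z\xi)=\sum_j\lambda_j(\xi)t^j$.
If $\xi$ is rational, so is this pushforward.
Thus Lem.\ \ref{lem:constants} gives
\begin{equation}\label{eq:vanishing}
\lambda_j(\xi)=0\qquad\text{for all rational }\xi\in A\text{ and }1\leq j\leq p-1.
\end{equation}

Next we construct a rational class congruent to $t$ modulo $JA$.
Let $\eta=\sum y_it^i$ be the class of Prop.\ \ref{prop:eta}.
By Lem.\ \ref{lem:ci} (i) there are $a_i\in\Lambda$ with $y_i\equiv a_i$ modulo $J$.
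Since $J\subset\Fil^1$ and $y_1\notin\Fil^1$, the element $a_1$ is a polynomial in the nilpotent class $h$ with non-zero constant term.
So $a_1$ is a unit of $\Lambda$, and the polynomial
\[
\varphi(t)=a_1t+a_2t^2+\dots+a_{p-1}t^{p-1}
\]
is invertible under composition modulo $t^p$.
That is, there is a polynomial $\psi$ with coefficients in $\Lambda$ such that $\psi(\varphi(t))=t$ in $\Lambda[t]/(t^p)$.
Put
\[
\xi=\psi(\eta-a_0)\in A.
\]
This class is rational, because $\eta$ and the elements of $\Lambda$ are.
Modulo $JA$ we have $\eta-a_0\equiv\varphi(t)$, and hence $\xi\equiv t$.

Now $J^3=0$ yields $(\xi-t)^3=0$, that is,
\[
t^3=\xi^3-3t\xi^2+3t^2\xi.
\]
Since $p\geq5$, the functional $\lambda_3$ is defined and (\ref{eq:vanishing}) holds for $j=1,2,3$.
Applying $\lambda_3$ to both sides, we find
\[
\int_Yz=\lambda_3(\xi^3)-3\lambda_2(\xi^2)+3\lambda_1(\xi)=0.
\]
This contradicts the choice of $z$.
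\end{proof}

\begin{rem}\label{rem:sharp}
Neither the restriction on $p$ nor smoothness can be dropped.
\begin{enumerate}
\item For the prime $2$, a Pfister neighbour of dimension $2^r+1$ defines a smooth quadric which splits the corresponding symbol of length $r+1$.
\item For $p=3$ and $r=1$, blow up a non-split Brauer--Severi surface in two closed points of degree $3$ in general position.
The result is a smooth cubic surface which splits a non-zero class of $\KM_2(k)/3$, if $k$ contains the third roots of unity.
\item Let ${\rm Nrd}$ be the reduced norm of the symbol algebra $(a_1,a_2)$ of degree $p$.
The singular hypersurface ${\rm Nrd}(x)=a_3x_0^p$ has $p^2+1$ variables and splits $\{a_1,a_2,a_3\}$ (cf.\ \cite{KrashenMatzri}).
\end{enumerate}
\end{rem}

\section{Splitting of cohomology classes: general case}

On a singular $Y$ the class $\eta$ is not available.
What remains is the Euler class computation of Lem.\ \ref{lem:ci} (ii), which we now carry out at height $r+1$.

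\begin{thm}\label{thm:general}
Let $Y\subset\PP^{N-1}_k$ be the closed subscheme defined by arbitrary forms of degrees $d_1,\dots,d_l$, and suppose $N>\sum_i(d_i)_{(p)}^{r+1}$.
For every non-zero $\alpha\in\KM_{r+1}(k)/p$ there is a point $y\in Y$ with $\alpha_{k(y)}\neq0$.
\end{thm}

\begin{proof}
If $\alpha$ survives at a point of $Y_L$ for some extension $L/k$, then it survives at the image of that point in $Y$.
So by Lem.\ \ref{lem:symbol} we may assume that $\alpha$ is a symbol with a norm variety $X$.

Let $\chi:\LL\rightarrow\FF_p$ be the ring homomorphism classifying the formal group law of $K(r+1)$, with $v=1$.
It is reduction modulo $p$ in dimension $0$, and it vanishes in dimensions not divisible by $p^{r+1}-1$.
For a projective $k$-scheme $V$, let $\chi_V:\Omega_*(V)\rightarrow\FF_p$ be the pushforward to $\LL$ followed by $\chi$.

First, $\chi_X=0$.
By Rem.\ \ref{rem:cobordism} (ii) we only have to check that $\chi(\tilde Z)=0$ for integral $Z\subset X$.
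If $\dim Z>0$, this holds because $\dim Z\leq D<p^{r+1}-1$.
If $Z$ is a closed point, it holds because its degree is divisible by $p$.

Second, $\chi_Y\neq0$.
Let $\varepsilon\in\Omega^l(\PP^{N-1})$ be the top Chern class of $\bigoplus_i\mathcal O(d_i)$, and put $w=\sum_i(d_i)_{(p)}^{r+1}\leq N-1$.
The bundle has a nowhere vanishing section on the complement of $Y$, so $\varepsilon$ vanishes there.
By Rem.\ \ref{rem:cobordism} (i), the class $h^{N-1-w}\varepsilon$ comes from $\Omega_*(Y)$.
Its image under
\[
\Omega^*(\PP^{N-1})=\LL[h]/(h^N)\longrightarrow\FF_p[h]/(h^N)
\]
is $h^{N-1-w}\prod_i[d_i](h)=uh^{N-1}$ with $u\in\FF_p^\times$.
Thus $\chi_Y$ takes the value $u$.

Now assume that $\alpha$ dies at every point of $Y$.
We show by induction on the dimension that $\chi(\tilde Z)=0$ for every integral closed $Z\subset Y$.
By Thm.\ \ref{thm:norm} (i), $X_{k(Z)}$ has a closed point of degree $e$ prime to $p$.
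Let $W$ be a resolution of its closure in $Z\times X$.
As $W$ maps to $X$, we have $\chi(W)=0$.
As $W\rightarrow Z$ is generically finite of degree $e$, Rem.\ \ref{rem:cobordism} (ii) and the induction hypothesis give $\chi(W)=e\,\chi(\tilde Z)$.
So $\chi(\tilde Z)=0$.
By Rem.\ \ref{rem:cobordism} (ii) again, $\chi_Y=0$, a contradiction.
\end{proof}

\subsection*{A counterexample.}
We now assemble the field of Theorem A.
The next theorem applies, for instance, to $k=\CC(x_0,\dots,x_r)$ and $\alpha=\{x_0,\dots,x_r\}$.

\begin{thm}\label{thm:field}
Let $p\geq5$, let $k$ be a field and let $\alpha\in\KM_{r+1}(k)/p$ be non-zero.
There is an extension $F/k$ with $\alpha_F\neq0$ and the following properties.
\begin{enumerate}
\item Every nonsingular system of forms over $F$ of degrees $d_1,\dots,d_l$ in $N>\sum_i(d_i)_{(p)}^r$ variables has a non-trivial zero.
\item Every system of forms over $F$ of degrees $d_1,\dots,d_l$ in $N>\sum_i(d_i)_{(p)}^{r+1}$ variables has a non-trivial zero.
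\item The absolute Galois group of $F$ is a pro-$p$ group of cohomological dimension $r+1$.
\end{enumerate}
\end{thm}

\begin{proof}
Call an extension $L$ of $k(\mu_p)$ admissible if $\alpha_L\neq0$.
Milnor $K$-theory commutes with filtered colimits, so a union of a chain of admissible fields is admissible.
If $L$ is admissible, then so is each of the following extensions of $L$:
\begin{itemize}
\item[(a)] the function field of a smooth complete intersection of positive dimension over $L$ satisfying the inequality in (i), by Thm.\ \ref{thm:smooth};
\item[(b)] the residue field of a suitable point on the projective scheme defined by a system over $L$ satisfying the inequality in (ii), by Thm.\ \ref{thm:general};
\item[(c)] the function field of a norm variety of a non-zero symbol in $\KM_{r+2}(L)/p$, by Thm.\ \ref{thm:norm} (iii) applied to that symbol;
\item[(d)] the fixed field of a $p$-Sylow subgroup of the absolute Galois group of $L$, by the usual transfer argument.
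\end{itemize}

Given an admissible $L$, well-order the set of all complete intersections, systems and symbols over $L$ occurring in (a), (b) and (c).
Go through this set by transfinite induction.
At each step, extend the object to the field constructed so far and apply the corresponding operation; a symbol that is already zero is skipped.
Take unions at limit ordinals, and apply (d) at the end.
This yields an admissible extension $L'/L$ with pro-$p$ absolute Galois group.
Over $L'$, all these complete intersections and systems have rational points, and all these symbols vanish.

Put $L_0=k(\mu_p)$, $L_{j+1}=L_j'$ and $F=\bigcup_jL_j$.
Then $F$ is admissible.
Every system over $F$ is defined over some $L_j$, so (ii) holds.
For the same reason, (i) holds when the complete intersection has positive dimension.
If it has dimension $0$, then $N=l+1$, and the inequality in (i) forces all $d_i$ to be prime to $p$.
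This case is covered by (ii).

An irreducible polynomial over $F$ is defined and irreducible over some $L_j$ with $j\geq1$, so its degree is a power of $p$.
Thus the absolute Galois group of $F$ is pro-$p$.
By construction, $\KM_{r+2}(F)/p=0$ and $\KM_{r+1}(F)/p\neq0$.
Since $F$ contains $\mu_p$, the norm residue isomorphism \cite{Voevodsky} gives $H^{r+2}(F,\ZZ/p)=0$ and $H^{r+1}(F,\ZZ/p)\neq0$.
For a pro-$p$ group this means that the cohomological dimension is $r+1$ (\cite{Serre} I.4.1).
\end{proof}

Since $d_{(p)}\leq d$, part (i) gives the first claim of Theorem A, and part (ii) shows that $F$ is $C_{r+1}$.
The remaining claim is contained in the following corollary.

\begin{cor}\label{cor:singular}
Let $F$ be as in Thm.\ \ref{thm:field}.
A form of degree $d$ in $N>d^r$ variables over $F$ has a non-trivial zero in each of the following cases.
\begin{enumerate}
\item The singular locus of its projective hypersurface has dimension $\delta<N-d_{(p)}^r-1$, where $\delta=-1$ if this locus is empty.
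\item The degree satisfies $d_{(p)}^{r+1}\leq d^r$.
This holds for all $d$ prime to $p$, and for all $d$ outside a set of density zero.
\end{enumerate}
\end{cor}

\begin{proof}
In case (i), restrict the form to a general linear subspace of codimension $\delta+1$.
By Bertini's theorem the restriction is nonsingular.
It has more than $d_{(p)}^r$ variables, so Thm.\ \ref{thm:field} (i) applies.

In case (ii), Thm.\ \ref{thm:field} (ii) applies directly.
If $d=d_{(p)}d'$ violates the inequality, then $d'^{\,r}<d_{(p)}$, and so $d'^{\,r+1}<d$.
Hence at most $x^{1/(r+1)}(1+\log_px)$ integers $d\leq x$ violate it.
\end{proof}

\begin{rem}\label{rem:open}
For $r\leq2$ the field $F$ is not $C_r$, because (\dag) is known in these cases.
For $r\geq3$, the same tower would give a negative answer to (\dag) itself if, for some $p$, the conclusion of Thm.\ \ref{thm:general} held for every hypersurface of degree $d$ with $N>d^r$.
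For $p\geq5$, Thm.\ \ref{thm:smooth} and Thm.\ \ref{thm:general} prove this except for singular hypersurfaces with $d^r<N\leq d_{(p)}^{r+1}$.
We have not been able to treat those.
\end{rem}

\end{document}
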